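\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\numberwithin{equation}{section}

\newcommand{\e}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\ee}{\varepsilon}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cY}{{\mathcal Y}}

\title{Primes of the form $a^2+b^2+1$ with variables in arbitrary dense sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
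We prove an asymptotic formula for the number of primes $a^2+b^2+1$ when each of the variables $a$ and $b$ carries an arbitrary bounded weight. This extends a classical theorem of Linnik. It rests on an inverse theorem which identifies the functions of $a^2+b^2$ that can correlate with a product $f(a)g(b)$.

We deduce that every set of integers of upper density greater than $2/3$ contains infinitely many pairs $a,b$ with $a^2+b^2+1$ prime, and that $2/3$ cannot be lowered. We also obtain the Hardy--Littlewood formula for prime values of $n^2+k$ for almost all $k$ of the shape $b^2+1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Prime values of a polynomial $P$ in two variables become much harder to count once the variables are confined to prescribed sets. The most demanding form of the problem is to evaluate
\begin{equation}\label{eq:question}
\sum_{a,b\leq X} f(a)g(b)\Lambda(P(a,b))
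\end{equation}
when nothing is known about $f$ and $g$ except their size. Here $\Lambda$ is the von Mangoldt function. For linear $P$, the circle method applies. For $P=a^2+b^2$, Fouvry and Iwaniec~\cite{FI} allowed one arbitrary weight, and Green and Sawhney~\cite{GS} treated two weights, for the forms $a^2+nb^2$, by means of Gowers norms. Both works use the factorisation of $P$ over a quadratic field. We study $P=a^2+b^2+1$, which is irreducible over $\C$.

\subsection{Linnik's problem in dense sets}

Let $r(n)$ be the number of representations of $n$ as a sum of two squares, let $\chi$ be the non-principal character modulo $4$, and put
\[ \kappa_p:=1+\frac{\chi(p)}{p(p-1)},\qquad \mathfrak S:=\prod_p\kappa_p. \]
The problem without weights was solved by Hooley~\cite{Hooley} under the generalized Riemann hypothesis, and then unconditionally by the dispersion method.

\begin{thmA}[Linnik~\cite{Linnik}, Bredikhin~\cite{Bredikhin}]
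As $x\to\infty$, we have $\sum_{n\leq x}r(n)\Lambda(n+1)\sim\pi\mathfrak S x$.
\end{thmA}

Iwaniec~\cite{Iwaniec} found the order of magnitude of the number of primes represented by a general quadratic polynomial in two variables. An asymptotic formula for the primes $a^2+b^2+1$, counted without multiplicity, was recently given by Jiang, Lau and L\"u~\cite{JLL}. Less is known about restrictions on $a$ and $b$ themselves. For the companion equation $p+a^2+b^2=N$, Blomer, Grimmelt, Li and Rydin Myerson~\cite{BGLR} handled divisibility conditions on $a$ and $b$ with enough uniformity to make both almost prime. To our knowledge, no published result allows even one of the two variables to range over an arbitrary set of positive density.

We allow both. The weights may favour some residue classes, so the main term has to be expressed through the local model
\[ \Lambda_w(n):=\prod_{p\leq w}\frac{p}{p-1}\one_{p\nmid n}. \]

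\begin{theorem}\label{thm:main}
As $X\to\infty$, uniformly for $2\leq w\leq\log X$ and for all complex-valued functions $f,g$ bounded by $1$,
\[ \sum_{a,b\leq X}f(a)g(b)\Lambda(a^2+b^2+1)=\sum_{a,b\leq X}f(a)g(b)\Lambda_w(a^2+b^2+1)+O(X^2w^{-1/16})+o(X^2). \]
\end{theorem}

Thus congruences are the only obstruction to finding primes $a^2+b^2+1$ on a dense product set. The worst obstruction comes from the prime $3$.

\begin{corollary}\label{cor:density}
Let $\ee>0$, and let $X$ be large in terms of $\ee$. If $A,B\subset[1,X]$ are sets of integers with $|A|+|B|\geq(\frac43+\ee)X$, then $a^2+b^2+1$ is prime for $\gg_\ee X^2/\log X$ pairs $(a,b)\in A\times B$. In particular, any set of positive integers of upper density greater than $2/3$ contains infinitely many such pairs.
\end{corollary}

Both constants are optimal, since $3\mid a^2+b^2+1$ whenever $3\nmid ab$. When there is no local bias, any positive density is enough.

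\begin{corollary}\label{cor:equi}
Let $A,B$ be sets of positive integers with natural densities $\delta_A,\delta_B>0$, each equidistributed among the residue classes of every fixed modulus. Then
\[ \big|\{(a,b)\in A\times B:\ a,b\leq X,\ a^2+b^2+1\text{ prime}\}\big|\sim\delta_A\delta_B\,\mathfrak S\,\frac{X^2}{2\log X}. \]
\end{corollary}

One may take for $A$ or $B$ the integers $n$ with no prime factor above $n^\ee$, those with an even number of prime factors, or those with $\{\sqrt2\,n^2\}<1/2$.

\subsection{Prime values of quadratic polynomials in one variable}

Hardy and Littlewood conjectured an asymptotic formula for $\sum_{n\leq X}\Lambda(n^2+k)$. Baier and Zhao~\cite{BZ} established it for almost all $k\leq X^2$, and the theorem of Fouvry and Iwaniec~\cite{FI} covers almost all squares $k\leq X^2$. The shifted squares are just as sparse, and the factorisation in $\Z[i]$ is no longer available for them. The case $f=1$ of Theorem~\ref{thm:main} gives the following.

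\begin{theorem}\label{thm:HL}
For all but $o(X)$ integers $b\leq X$, writing $k=b^2+1$, we have
\[ \sum_{n\leq X}\Lambda(n^2+k)=(1+o(1))\,X\prod_{2<p\leq\frac12\log X}\Big(1-\frac1{p-1}\Big(\frac{-k}{p}\Big)\Big). \]
\end{theorem}

Our argument uses compactness and gives no rate for the terms $o(\cdot)$. In particular it says nothing about sets of density zero, such as the primes.

\section{Overview}

Put $G(n)=\Lambda(n+1)-\Lambda_w(n+1)$. We want cancellation in $\sum f(a)g(b)G(a^2+b^2)$. The circle method just fails here: the second moment of the exponential sum over primes and the fourth moment of the two quadratic sums give the trivial bound, up to logarithms.

We use instead the symmetries of $G(|z|^2)$ as a function of $z=a+ib$. A typical $z$ has many small Gaussian prime factors $\varpi$, and replacing $\varpi$ by $\bar\varpi$ does not change $|z|$. The Cauchy--Schwarz inequality then removes $G$ and leaves a correlation of $f$ and $g$ along four linear forms, which is controlled by the Gowers $U^3$ norm. This is a variant of K\'atai's orthogonality argument~\cite{Katai}, which Frantzikinakis and Host~\cite{FH} combined with nilsequences. The use of small primes to move among the representations of an integer, in additive problems with a prime, goes back to Bredikhin and Linnik~\cite{BL}. An analysis of two-step nilsequences shows that the phases $\e(\alpha a^2)\e(\alpha b^2)$ are the only ones which survive. This gives the following inverse theorem.

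\begin{theorem}\label{thm:inverse}
Let $X\to\infty$, and let $v\to\infty$ with $v\leq\log X$. Let $G$ be a function, depending on $X$, such that $|G(n)|\leq\Lambda(n+1)+\Lambda_v(n+1)$ and
\begin{equation}\label{eq:hyp}
\sup_{\alpha\in\R}\ \sup_{x\leq4X^2}\Big|\sum_{n\leq x}r(n)G(n)\e(\alpha n)\Big|=o(X^2).
\end{equation}
Then $\sum_{a,b\leq X}f(a)g(b)G(a^2+b^2)=o(X^2)$, uniformly for $f,g$ bounded by $1$.
\end{theorem}

The hypothesis is supplied by the next statement.

\begin{prop}\label{prop:expsum}
Let $x\to\infty$, and let $v\to\infty$ with $v\leq\log\log\log x$. Uniformly for $\alpha\in\R$,
\[ \sum_{1<n\leq x}r(n-1)\big(\Lambda(n)-\Lambda_v(n)\big)\e(\alpha n)=o(x). \]
\end{prop}

Opening $r$ as a divisor sum would call for a Bombieri--Vinogradov theorem of level $1/2$ with the twist $\e(\alpha n)$. The results of Shao and Ter\"av\"ainen~\cite{ST} reach $1/3$, or $1/2$ with well-factorable weights, and do not suffice. We therefore give a full proof. We extract small prime factors from $n-1$ and apply the dispersion method, which leads to a determinant equation. We multiply that equation by a product of auxiliary primes, so that its solutions become the edges of a graph of large degree, and we estimate a high moment of the graph. This device is due to OpenAI's work on shifted primes~\cite{OAa,OAb}; see also~\cite{LWW,JLL}. We use no result from those papers. In our setting the phase itself produces the cancellation, because each vertex is given a large prime which it shares with none of its neighbours.

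Section~\ref{sec:lemmas} collects the auxiliary results. Theorem~\ref{thm:inverse} is proved in Section~\ref{sec:inverse}. Sections~\ref{sec:minor} and~\ref{sec:major} treat the minor and major arcs of Proposition~\ref{prop:expsum}. The results of the introduction are deduced in Section~\ref{sec:appl}.

\subsubsection*{Notations}

We write $\e(t)=\e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\Z$. The letter $p$ denotes a rational prime and $\varpi$ a Gaussian prime. An integer is \emph{$y$-rough} if it has no prime factor $\leq y$. We put $(f\otimes g)(a+ib)=f(a)g(b)$. The norm $\|\cdot\|_{U^3[X]}$ is the usual normalized Gowers norm on $[1,X]$. A \emph{quadratic polynomial} has real coefficients and degree at most $2$.

\section{Lemmas}\label{sec:lemmas}

The first lemma compares local models of different levels, in the manner of Tao and Ter\"av\"ainen~\cite{TT}.

\begin{lemma}\label{lem:sieve}
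Fix $u\geq10$ and a non-zero $\sigma\in\Z[i]$. Let $X\to\infty$ and $2\leq w\leq y\leq X^{1/u}$. The implied constants below are absolute.

{\rm(i)} If $y\geq|\sigma|^2$, then
\[ \sum_{|z|\leq2X,\ \sigma\mid z}\Lambda_y(|z|^2+1)=\big(1+O(\e^{-u/10})+o(1)\big)\frac{4\pi X^2}{\varphi(|\sigma|^2)}\prod_{p\leq y,\ p\nmid|\sigma|^2}\kappa_p. \]

{\rm(ii)} Suppose that $|\sigma|^2$ has at most two prime factors. Fix non-zero linear forms $\lambda_1,\dots,\lambda_4:\Z[i]\to\Z$. Uniformly for functions $f_j$ bounded by $1$,
\[ \frac{|\sigma|^2}{X^2}\sum_{|\sigma\zeta|\leq2X}(\Lambda_y-\Lambda_w)(|\sigma\zeta|^2+1)\prod_{j=1}^4f_j(\lambda_j(\zeta))\ll w^{-1/16}+\e^{-u/160}+o(1). \]
\end{lemma}

\begin{proof}
The conic $a^2+b^2+1=0$ has $p-\chi(p)$ points modulo $p$. So $\frac p{p-1}\one_{p\nmid|\sigma\zeta|^2+1}$ has mean $\kappa_p$ if $p\nmid|\sigma|^2$, and equals $p/(p-1)$ otherwise. Part (i) follows from the fundamental lemma of the sieve~\cite[Lemma~6.3]{IK} with level $X^{1/10}$.

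For (ii), let $v_j$ be a primitive vector in the kernel of $\lambda_j$. We translate $\zeta$ by $\sum h_jv_j$ and average over $1\leq h_j\leq\sqrt X$, at a cost $o(1)$. The factor $f_j$ does not depend on $h_j$. By four applications of Cauchy--Schwarz, the sixteenth power of the resulting sum is at most a constant times the mean of
\[ \prod_{\iota\in\{0,1\}^4}(\Lambda_y-\Lambda_w)(|\sigma\zeta_\iota|^2+1),\qquad\zeta_\iota:=\zeta+\sum_jh_j^{(\iota_j)}v_j, \]
over $|\sigma\zeta|\leq2X$ and $1\leq h_j^{(0)},h_j^{(1)}\leq\sqrt X$. For $S\subset\{0,1\}^4$, let $\beta_p(S)$ be the mean of $\prod_{\iota\in S}\frac p{p-1}\one_{p\nmid|\sigma\zeta_\iota|^2+1}$ modulo $p$. If $p\nmid2|\sigma|^2$, the conic meets each line in at most two points. Two distinct conditions $p\mid|\sigma\zeta_\iota|^2+1$ then hold together with probability $O(p^{-2})$, so $\beta_p(S)=1+O(p^{-2})$. For the remaining primes, at most three in number, $\beta_p(S)=1+O(1/p)$. We expand the product and apply the fundamental lemma to each term. The mean equals
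\[ \prod_{p\leq w}\beta_p(\{0,1\}^4)\sum_S(-1)^{|S|}\prod_{w<p\leq y}\beta_p(S)+O(\e^{-u/10})+o(1). \]
The first product is bounded and each of the others is $1+O(1/w)$. This proves (ii).
\end{proof}

For $n\leq5X^2$ we have $\Lambda(n)\ll u\Lambda_{X^{1/u}}(n)$, unless $n$ is a power of a prime $p\leq X^{1/u}$. These exceptions are always negligible. Hence, for fixed $\sigma$, large $X$ and $v$ as in Theorem~\ref{thm:inverse},
\begin{equation}\label{eq:upper}
\sum_{|z|\leq2X,\ \sigma\mid z}(\Lambda+\Lambda_v)(|z|^2+1)\ll\frac{X^2}{\varphi(|\sigma|^2)}.
\end{equation}

For larger moduli we need a consequence of Weil's bound for Kloosterman sums.

\begin{lemma}[\cite{Tolev}]\label{lem:circle}
Let $\varrho(d)$ be the number of solutions to $a^2+b^2+1\equiv0\pmod d$. For $d\leq x$,
\[ \sum_{1<n\leq x,\ d\mid n}r(n-1)=\frac{\pi x\varrho(d)}{d^2}+O_\ee\big((d^{1/2}+x^{1/3})x^\ee\big). \]
\end{lemma}

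Next comes Hooley's estimate~\cite{Hooley} for divisors close to $\sqrt x$, in a slightly wider range.

\begin{lemma}\label{lem:hooley}
Let $Y=\sqrt x\exp(-(\log x)^{1/40})$ and $M(m)=\max_{t\leq\sqrt x}\big|\sum_{d\mid m,\,Y<d\leq t}\chi(d)\big|$. Then
\[ \sum_{1<n\leq x}(\Lambda(n)+1)M(n-1)\ll x(\log x)^{-1/100}. \]
\end{lemma}

\begin{proof}
Let $\Delta(m,\chi)$ be the supremum of $|\sum_{d\mid m,\,t<d\leq t'}\chi(d)|$ over $0<t\leq t'\leq\e t$. By~\cite[Th\'eor\`eme~1.1]{BT},
\[ \sum_{m\leq x}\Delta(m,\chi)^2\ll x(\log x)^{o(1)}. \]
We have $\Delta(mn,\chi)\leq\tau(m)\Delta(n,\chi)$ for coprime $m,n$. So~\cite[Theorem~3]{NT} applies, and gives
\[ \sum_{p\leq x}\Delta(p-1,\chi)^2\ll\frac x{(\log x)^2}\sum_{m\leq x}\frac{\Delta(m,\chi)^2}m\ll x(\log x)^{-1+o(1)}. \]
By~\cite[Theorems~1 and~6]{Ford}, the proportion of integers $m\leq x$, and of shifted primes $p-1\leq x$, having a divisor in $(Y,\sqrt x]$ is $O((\log x)^{-0.086\cdot39/40})$. Since $M(m)\ll(\log x)^{1/40}\Delta(m,\chi)$ and $\frac1{40}-0.043\cdot\frac{39}{40}<-\frac1{100}$, the lemma follows by Cauchy--Schwarz.
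\end{proof}

We finally quote two results of Green and Tao. The first is a weak form of the arithmetic regularity lemma.

\begin{lemma}[{\cite[Theorem~1.2]{GTreg}}]\label{lem:reg}
For $\ee>0$ and $f:[1,X]\cap\Z\to[0,1]$, there is a nilsequence $f_1$ of degree at most $2$ and complexity $O_\ee(1)$, with values in $[0,1]$, such that $\|f-f_1\|_{U^3[X]}\leq\ee$.
\end{lemma}

\begin{lemma}[{\cite[Lemma~4.5]{GTnil}}]\label{lem:rec}
Let $0<4\ee\leq\eta<1/2$ and $N\geq\eta^{-C}$, with $C$ a large absolute constant. If $\|\alpha_2n^2+\alpha_1n+\alpha_0\|\leq\ee$ for at least $\eta N$ integers $1\leq n\leq N$, then $\|k\alpha_2\|\ll\ee\eta^{-O(1)}N^{-2}$ for some integer $1\leq k\ll\eta^{-O(1)}$.
\end{lemma}

\section{Functions of the norm against product weights}\label{sec:inverse}

In this section we prove Theorem~\ref{thm:inverse}. For $F$ supported in $|z|\leq2X$, let
\[ S(F):=X^{-2}\sum_{z\in\Z[i]}F(z)G(|z|^2). \]
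By~\eqref{eq:upper} we have $S(F)\ll\sup|F|$, so we may approximate $F$ uniformly. We let $X$ tend to infinity along an arbitrary sequence, with $f$ and $g$ depending on $X$ and supported in $[1,X]$. It suffices to find, for each $\ee>0$, a subsequence on which $|S(f\otimes g)|\leq\ee$. We shall therefore pass to subsequences freely.

\subsection{Rotating by Gaussian primes}

Fix a finite set $\cP$ of Gaussian primes whose norms are distinct odd primes, such that $L:=\sum_{\varpi\in\cP}|\varpi|^{-2}\geq2$. Put $w=L^{16}$ and
\[ C(\sigma):=\frac{|\sigma|^2}{X^2}\sum_{\zeta\in\Z[i]}\Lambda_w(|\sigma\zeta|^2+1)F(\sigma\zeta)\overline{F(\bar\sigma\zeta)}. \]

\begin{lemma}\label{lem:rot}
Let $|F|\leq1$. For large $X$, with $\varpi$ running over $\cP$, we have
\begin{align}
S(F)&=\frac1{LX^2}\sum_zG(|z|^2)\sum_{\varpi\mid z}F(z)+O(L^{-1/3}),\label{eq:TK}\\
S(F)&=\frac1{LX^2}\sum_zG(|z|^2)\sum_{\bar\varpi\mid z}F(z\varpi/\bar\varpi)+O(L^{-1/3}).\label{eq:rot}
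\end{align}
If $F=f\otimes g$ with $f,g$ bounded by $1$, then moreover
\begin{equation}\label{eq:katai}
|S(F)|^2\ll L^{-2/3}+(\log L)\max_{\varpi_1\neq\varpi_2}|C(\varpi_1\bar\varpi_2)|.
\end{equation}
\end{lemma}

\begin{proof}
Take $u=200\log L$ and $\nu=u\Lambda_{X^{1/u}}+\Lambda_v$. Apart from the negligible exceptions noted above, $G(n)\ll\nu(n+1)$. Let $\Omega(z)$ count the $\varpi\in\cP$ dividing $z$. Apply Lemma~\ref{lem:sieve}(i) with $\sigma=1$, $\varpi$ and $\varpi_1\varpi_2$. With respect to the weight $\nu(|z|^2+1)$, the function $\Omega$ has mean $L+O(1)$ and mean square $L^2+O(L)$. Therefore
\[ \sum_{|z|\leq2X}\nu(|z|^2+1)(\Omega(z)-L)^2\ll uLX^2. \]
Cauchy--Schwarz and~\eqref{eq:upper} give~\eqref{eq:TK}. The map $z\mapsto z\varpi/\bar\varpi$ is a bijection from the multiples of $\bar\varpi$ to those of $\varpi$ which preserves $|z|$. This turns~\eqref{eq:TK} into~\eqref{eq:rot}.

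Applying Cauchy--Schwarz to~\eqref{eq:rot}, we get
\[ |S(F)|^2\ll L^{-2/3}+\frac1{L^2X^2}\sum_z\nu(|z|^2+1)\Big|\sum_{\bar\varpi\mid z}F(z\varpi/\bar\varpi)\Big|^2. \]
The diagonal contributes $O(u/L)$. For $\varpi_1\neq\varpi_2$, write $z=\bar\varpi_1\bar\varpi_2\zeta$ and $\sigma=\varpi_1\bar\varpi_2$. The summand becomes $\nu(|\sigma\zeta|^2+1)F(\sigma\zeta)\overline{F(\bar\sigma\zeta)}$. By Lemma~\ref{lem:sieve}(ii), its sum over $\zeta$ is $O(uX^2|\sigma|^{-2}(|C(\sigma)|+L^{-1}))$. Summing over the pairs gives~\eqref{eq:katai}.
\end{proof}

From now on $\sigma=s+it$ is one of the numbers $\varpi_1\bar\varpi_2$. Its norm is a product of two distinct odd primes. Hence $st\neq0$, $(\sigma,\bar\sigma)=1$ and $(s^2-t^2,s^2+t^2)=1$.

\subsection{Reduction to theta functions}

\subsubsection{Control by the $U^3$ norm}

We claim that for $f,g$ bounded by $1$,
\begin{equation}\label{eq:U3}
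C(\sigma)\ll_{L,\sigma}\min\big(\|f\|_{U^3[X]},\|g\|_{U^3[X]}\big).
\end{equation}
Expand $\Lambda_w(|z|^2+1)$ in additive characters of $z=\sigma\zeta$. They can be absorbed into the first copies of $f$ and $g$ without changing their Gowers norms. We are left with a correlation along the forms
\[ s\zeta_1-t\zeta_2,\qquad t\zeta_1+s\zeta_2,\qquad s\zeta_1+t\zeta_2,\qquad-t\zeta_1+s\zeta_2\qquad(\zeta=\zeta_1+i\zeta_2), \]
no two of which are proportional. The sum is unchanged if $\zeta$ runs modulo a suitable prime $\asymp_\sigma X$: a congruence $\bar\sigma z\equiv\sigma z'$ with $|z|,|z'|\leq2X$ is then an equality, and forces $\sigma\mid z$. The generalized von Neumann inequality for four forms now gives~\eqref{eq:U3}.

Choosing $L$ large in~\eqref{eq:katai}, we see that $S(f\otimes g)$ is as small as we please once $f$ or $g$ has small enough $U^3$ norm. By linearity and Lemma~\ref{lem:reg}, we may thus assume that each of $f$ and $g$ is a nilsequence of degree at most $2$ and bounded complexity, multiplied by $V(a/X)$ for a fixed continuous $V$ supported in $(0,1)$.

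\subsubsection{Theta functions}

Let $E$ be an alternating form on $\R^m$ which is integral on $\Z^m$. A \emph{theta function of type $E$} is a continuous function $\phi:\R^m\to\C$ such that
\[ \phi(x+k)=\epsilon(k)\,\e(\tfrac12E(k,x))\,\phi(x)\qquad(k\in\Z^m), \]
where $|\epsilon(k)|=1$. Unless $\phi=0$, this forces $\epsilon(k+k')=\epsilon(k)\epsilon(k')\e(\frac12E(k,k'))$. For $c\in\R^m$, the function
\[ \phi_c(x):=\e(\tfrac12E(c,x))\phi(x+c) \]
obeys the same law as $\phi$. Hence $|\phi_c-\phi|$ is periodic, and $\phi_c\to\phi$ uniformly as $c\to0$.

Along a subsequence, the nilmanifold attached to $f$ is fixed, and its Lipschitz function converges uniformly. In exponential coordinates the group is $\R^m\times\R^{m'}$, with law
\[ (x,y)(x',y')=(x+x',y+y'+\tfrac12[x,x']). \]
Here $\R^{m'}$ is the second term of the filtration, and the lattice projects onto $\Z^m$. A polynomial sequence has $x$ affine and $y$ quadratic. A continuous function on the nilmanifold is a uniform limit of finite sums of functions $\e(\xi(y))\phi(x)$, with $\xi$ a vertical frequency. Invariance under the lattice says that $\phi$ is a theta function of type $\xi([\cdot,\cdot])$. We may therefore assume that
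\[ f(a)=V(a/X)\,\e(q(a))\,\phi(\theta a+c), \]
where $\phi$ is fixed, while $\theta,c\in\R^m$ and the quadratic polynomial $q$ depend on $X$. The same holds for $g$. Taking the direct sum of the two spaces, we may use the same $m$ and the same $\theta$ for both.

\subsubsection{Removing the rational part}

Call $\omega\in\R^r$, depending on $X$, \emph{irrational} if $X\|k\cdot\omega\|\to\infty$ for each non-zero $k\in\Z^r$. Along a subsequence, each quantity $X\|k\cdot\theta\|$ is either bounded or tends to infinity. The vectors $k$ of the first kind form a subgroup of $\Z^m$. In a basis adapted to it, $\theta=(\omega,\theta')$, where $\omega\in\R^r$ is irrational and $\theta'\in q_0^{-1}\Z^{m-r}+O(1/X)$ for a fixed integer $q_0$.

We split $a$ into classes modulo $q_0$ and, by a continuous partition of unity, into intervals of length $\ee X$. On each piece, along a subsequence,
\[ \theta a+c=(\omega a,0)+c_0+k(a)+\delta(a). \]
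Here $c_0$ is fixed, $k$ and $\delta$ are affine functions of $a$, $k(a)\in\Z^m$, and $\delta(a)=O(\ee)$. Removing $k(a)$ multiplies $\phi$ by a quadratic phase in $a$. So does removing $\delta(a)$, up to an error which tends to $0$ with $\ee$. The function $x\mapsto\phi((x,0)+c_0)$ is a theta function on $\R^r$. We are thus reduced to
\begin{equation}\label{eq:model}
F(a+ib)=\prod_{j=1}^2V_j(n_j/X)\one_{n_j\equiv a_j\ ({\rm mod}\ q_0)}\e(q_j(n_j))\phi_j(\omega n_j),\qquad(n_1,n_2)=(a,b),
\end{equation}
where $\phi_j$ is a theta function of type $E_j$ on $\R^r$. Only the irrational vector $\omega$ and the quadratic polynomials $q_1,q_2$ depend on $X$. The function $F$ is still a product, so~\eqref{eq:katai} applies to it after normalization.

Identify $\R^r\times\R^r$ with $\C^r$, and put $\Phi=\phi_1\otimes\phi_2$, of type $E=E_1\oplus E_2$. Then
\begin{equation}\label{eq:Csigma}
C(\sigma)=\frac{|\sigma|^2}{X^2}\sum_\zeta B(\zeta)\e(q(\zeta))\Psi(\zeta\omega),\qquad\Psi(x):=\Phi(\sigma x)\overline{\Phi(\bar\sigma x)}.
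\end{equation}
Here $q$ is a quadratic polynomial, and $B$ is a fixed periodic function times a fixed continuous function of $\zeta/X$. It is supported in $|\sigma\zeta|\leq2X$ and bounded independently of $\sigma$.

We say that $\sum q_{jk}\zeta_1^j\zeta_2^k$ is \emph{major} if, for some fixed integer $h\geq1$, we have $\|hq_{jk}\|\ll X^{-j-k}$ whenever $j+k\geq1$. By Weyl's inequality, if $|\sum B(\zeta)\e(q(\zeta))|\gg X^2$ along a subsequence, then $q$ is major along it.

\subsection{The case $E_1\neq E_2$}

\begin{lemma}\label{lem:leibman}
Let $\psi$ be a theta function of type $E'$ on $\R^m$, and let $A$ be an integer $m\times r$ matrix with $E'(A\cdot,A\cdot)\neq0$. If $\omega$ is irrational, then
\[ \sum_{n\in I}\e(q(n))\psi(nA\omega+c)=o(X), \]
uniformly in $c\in\R^m$, in the quadratic polynomial $q$, and in intervals $I$ of length $O(X)$.
\end{lemma}

\begin{proof}
After changing $q$, we may assume that $c\in[0,1]^m$ and replace $\psi(\cdot+c)$ by $\psi_c$. Give $\R^r\times\R$ the group law above, with bracket $E'(A\cdot,A\cdot)$. The functions $\e(y)\psi_c(Ax)$ form a compact family of continuous functions of mean zero on a fixed nilmanifold of this group. As the bracket is non-zero, the horizontal torus is $\R^r/\Z^r$. Our sum runs along the polynomial orbit $(n\omega,q(n))$. By~\cite[Theorem~2.9]{GTnil}, if such an orbit of length $\gg X$ fails to equidistribute, then $\|k\cdot\omega\|\ll1/X$ for some bounded $k\neq0$. This is excluded.
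\end{proof}

For $x\in\R^r$, the real and imaginary parts of $\sigma(1+i)x$ are $(s-t)x$ and $(s+t)x$. Those of $\bar\sigma(1+i)x$ are the same in the opposite order. The type of $\Psi$, restricted to these vectors $(1+i)x$, is therefore $4st(E_2-E_1)\neq0$. We split~\eqref{eq:Csigma} into progressions in the direction $1+i$ on which $B$ is nearly constant. Lemma~\ref{lem:leibman} gives $C(\sigma)=o(1)$. By~\eqref{eq:katai} with $L$ arbitrarily large, $S(F)=o(1)$.

\subsection{The case $E_1=E_2\neq0$}

Now $E$ is invariant under rotations, and $C(\sigma)$ need not tend to zero. We show instead that
\begin{equation}\label{eq:decay}
C(\sigma)\ll_{L,F}|\sigma|^{-1}+o(1).
\end{equation}
Both $\Phi(\sigma x)$ and $\Phi(\bar\sigma x)$ have type $E'=|\sigma|^2E$. So $\Psi$ has type $0$, and has a Fourier series $\sum_lc_l\e(l\cdot x)$, in which $l$ runs over a coset of $\Z^{2r}$. The polynomials $q(\zeta)+l\cdot(\zeta\omega)$ cannot be major for two values of $l$ along the same subsequence, because $\omega$ is irrational. Approximating $\Psi$ by its Fej\'er means, we obtain
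\[ C(\sigma)\ll_{L,F}\sup_l|c_l|+o(1). \]

Fix $l$, and put $\Phi_1(x)=\Phi(\sigma x)\e(-l\cdot x)$ and $\Phi_2(x)=\Phi(\bar\sigma x)$. These obey the same transformation law under $\Z[i]^r$. In the Hilbert space of functions with that law, with inner product taken over $\C^r/\Z[i]^r$, we have $c_l=\langle\Phi_1,\Phi_2\rangle$. The operators
\[ T_\eta\psi(x):=\e(-\tfrac12E'(\eta,x))\psi(x+\eta) \]
satisfy $T_\eta T_{\eta'}=\e(E'(\eta,\eta'))T_{\eta'}T_\eta$. They act unitarily on our space whenever $E'(\eta,\Z[i]^r)\subset\Z$.

Choose $k,k'\in\Z^r$ with $E_1(k,k')\neq0$, and take $\eta=k/\sigma$ and $\eta'=k'/\bar\sigma$. Both satisfy the integrality condition. The function $\Phi_1$ is an eigenvector of $T_\eta$, and $\Phi_2$ is an eigenvector of $T_{\eta'}$. Moreover
\[ E'(\eta,\eta')=\frac{E(k,\sigma^2k')}{|\sigma|^2}=\frac{s^2-t^2}{s^2+t^2}E_1(k,k') \]
has denominator $n\gg_F|\sigma|^2$. The vectors $T_{\eta'}^j\Phi_1$, for $0\leq j<n$, are thus eigenvectors of $T_\eta$ with distinct eigenvalues, and are orthogonal. Each has an inner product of modulus $|c_l|$ with $\Phi_2$. Bessel's inequality gives $n|c_l|^2\leq\sup|\Phi|^4$, which proves~\eqref{eq:decay}.

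For $L$ in any prescribed interval of length one, we may choose $\cP$ to consist of arbitrarily large primes. So~\eqref{eq:katai} again gives $S(F)=o(1)$.

\subsection{The case $E_1=E_2=0$}

Expanding the $\phi_j$ in Fourier series, we may assume that $\phi_j=1$. Up to a constant, write
\[ q_1(a)+q_2(b)=\alpha(a^2+b^2)+\gamma_1a^2+\gamma_2a+\gamma_3b. \]
The phase in~\eqref{eq:Csigma} is then $-4st\gamma_1\zeta_1\zeta_2-2t\gamma_2\zeta_2+2t\gamma_3\zeta_1$. If $C(\sigma)=o(1)$ for every choice of $\cP$ and $\sigma$, we conclude by~\eqref{eq:katai}. Otherwise $\gamma_1a^2+\gamma_2a+\gamma_3b$ is major along a subsequence. We may then assume that
\[ F(z)=\e(\alpha|z|^2)\psi(z)V(z/X), \]
where $\psi$ is a fixed function on $\Z[i]/(h)$ for some integer $h\geq1$, and $V$ is a fixed continuous function supported in $|z|\leq2$.

Let $c\in(\Z[i]/(h))^\times$ and $\vartheta\in\R$. By Hecke's theorem on Gaussian primes in sectors and residue classes, we can choose $\cP$, with $L$ as large as we like, so that $\varpi\equiv c\pmod h$ and $\varpi/\bar\varpi$ is as close as we like to $\e(\vartheta)$. We apply~\eqref{eq:rot}, and then~\eqref{eq:TK} for the conjugate set of primes. This shows that $S(F)$ changes by $o(1)$ when $\psi(z)V(z/X)$ is replaced by $\psi(zc/\bar c)V(\e(\vartheta)z/X)$. We average over $c$ and $\vartheta$, and then over the substitutions $z\mapsto i^kz$. We may thus assume that $V$ is radial, and that $\psi$ is invariant under multiplication by $i$ and by every $c/\bar c$.

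By Hilbert's Theorem~90, a unit of norm $1$ in $\Z[i]\otimes\Z_p$ has the form $c/\bar c$ with $c$ a unit, up to a factor $i$ when $p=2$. So $\psi$ is invariant under all units of norm $1$ in $\prod_{p\mid h}\Z[i]\otimes\Z_p$.

Call $h$-part of an integer, or of a Gaussian integer, its largest divisor composed of primes dividing $h$. Fix $j\geq1$. Suppose that $z$ and $z'$ have the same $h$-part, of norm dividing $h^j$, and that $|z|^2\equiv|z'|^2\pmod{8h^{j+1}}$. At each $p\mid h$, the quotient $z'/z$ is a unit whose norm is the square of an element of $1+h\Z_p$. Hence $\psi(z)=\psi(z')$. The solutions of $|z|^2=n$ are equally divided among the possible $h$-parts. It follows that there is a fixed function $\psi_j$, of period $8h^{j+1}$ and bounded by $\sup|\psi|$, such that
\[ \sum_{|z|^2=n}\psi(z)=r(n)\psi_j(n) \]
whenever the $h$-part of $n$ divides $h^j$. For the other $n$, the number $z$ is divisible by one of $O_h(j)$ Gaussian integers of norm $p^j$ or $p^{j+1}$, with $p\mid h$. By~\eqref{eq:upper},
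\[ S(F)=X^{-2}\sum_nr(n)G(n)\psi_j(n)V(\sqrt n/X)\e(\alpha n)+O_F(j2^{-j}). \]
We expand $\psi_j$ in additive characters and approximate $V$ by step functions. The main term is $o(1)$ by~\eqref{eq:hyp}. Letting $j\to\infty$ completes the proof of Theorem~\ref{thm:inverse}.

\section{Convolutions on the minor arcs}\label{sec:minor}

The notation of this section is independent of the previous one. Let $x$ be a large integer, and put
\[ \cL=(\log x)^{1/10000},\qquad Q=\exp(\cL^{100}). \]
We call $\alpha$ \emph{minor} if $\|q\alpha\|>Q/x$ for all $1\leq q\leq Q$. By Dirichlet's theorem, a minor $\alpha$ satisfies $|\alpha-a/q|\leq q^{-2}$ for some reduced fraction with $Q<q\leq x/Q$.

\begin{prop}\label{prop:minor}
Uniformly for minor $\alpha$, we have $\sum_{n\leq x}\Lambda(n)r(n-1)\e(\alpha n)=o(x)$.
\end{prop}

\subsection{First reductions}

Let $J=10^5$. For $1\leq j\leq J$, let $\cQ_j$ be the set of primes $p\equiv1\pmod4$ with
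\[ \lfloor\cL^{j/(J+1)}\rfloor<\frac{\log p}{\log2}\leq\lfloor\cL^{(j+1)/(J+1)}\rfloor. \]
Define $\cQ_0$ in the same way, with the bounds $\lfloor\cL^2\rfloor$ and $\lfloor\cL^3\rfloor$. These sets are disjoint, their elements exceed any fixed power of $\log x$, and $\sum_{p\in\cQ_j}1/p\to\infty$ for each $j$. Let $\omega_j(k)$ count the primes of $\cQ_j$ dividing $k$. With $\ell$ running over the products $p_0p_1\cdots p_J$, where $p_j\in\cQ_j$, put
\[ \tilde r(m):=\sum_{\ell k=m}\delta_k,\qquad\delta_k:=2^{J+1}r(k)\prod_{j=0}^J\frac1{1+\omega_j(k)}. \]
Then $0\leq\tilde r\leq2^{J+1}r$. We have $\tilde r(m)=r(m)$ if $m$ has a prime factor in each $\cQ_j$ and is not divisible by the square of any prime in these sets. By an upper bound sieve, the number of $z\in\Z[i]$ such that $|z|^2+1\leq x$ is prime and $\omega_j(|z|^2)=0$ is $\ll(x/\log x)\prod_{p\in\cQ_j}(1-2/p)$. The integers with a repeated factor are trivially negligible. Therefore
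\begin{equation}\label{eq:rtilde}
\sum_{n\leq x}\Lambda(n)\,|r(n-1)-\tilde r(n-1)|=o(x).
\end{equation}

Split each $\cQ_j$ into dyadic pieces $\cP_j=\cQ_j\cap(P_j,2P_j]$, where $P_j$ is a power of $2$. This divides the integers $\ell$ into at most $\cL^{J+3}$ boxes $\cB$. Within a box, $\ell\asymp L:=P_0\cdots P_J$. For a sequence $c(n)$, put
\[ \Sigma(c):=\sum_{k\geq1}\Big|\sum_{\ell\in\cB,\ \ell k<x}c(\ell k+1)\e(\alpha\ell k)\Big|^2. \]
We also set
\[ s=\lfloor\cL^{20}\rfloor,\qquad\Delta=s^J. \]
Suppose that for every box
\begin{equation}\label{eq:goal}
\Sigma(c)\ll xL\Delta^{-1/4}.
\end{equation}
Since $\sum_{k\leq x/L}\delta_k^2\ll(x/L)\log x$, Cauchy--Schwarz then gives
\begin{equation}\label{eq:saving}
\sum_{1<n\leq x}c(n)\tilde r(n-1)\e(\alpha n)\ll x(\log x)^{1/2}\cL^{J+3}\Delta^{-1/8}\ll x(\log x)^{-10}.
\end{equation}

\subsection{Type I sums}

\begin{lemma}\label{lem:typeI}
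The bound~\eqref{eq:goal} holds for $c(n)=\sum_{d\mid n,\,d\leq x^{1/10}}\lambda_d$, where $|\lambda_d|\leq1$.
\end{lemma}

\begin{proof}
We open the square and the two divisor sums. The variable $k$ then runs over an interval, in at most one class modulo $d=[d_1,d_2]$. The terms $\ell=\ell'$ contribute $O(x(\log x)^3)$. Each pair $\ell\neq\ell'$ contributes
\[ \ll\sum_{d\leq x^{1/5}}\tau(d)^2\min\big(x/d,\|\alpha(\ell-\ell')d\|^{-1}\big). \]
Without the factor $\tau(d)^2$, this is
\[ \ll\sum_{n\leq x^{1/4}}\min(Lx/n,\|\alpha n\|^{-1})\ll LxQ^{-1}\log x, \]
by Vinogradov's lemma~\cite[Chapter~25]{Davenport}. We restore $\tau(d)^2$ by Cauchy--Schwarz. As $L=Q^{o(1)}$, these pairs contribute $O(x)$ in total.
\end{proof}

\subsection{Type II sums}

\begin{lemma}\label{lem:typeII}
Fix $\ee>0$ and let $x^\ee/2\leq N\leq x^{1/2-\ee}$. Let $(\beta_m)$ and $(\gamma_n)$ be bounded by $1$ and supported on the $x^\ee$-rough integers of $[1,x/N]$ and $(N,2N]$ respectively. Then~\eqref{eq:goal} holds for $c=\beta*\gamma$, with a constant depending on $\ee$.
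\end{lemma}

For the proof, we put
\[ P=P_0,\qquad K=2^{J\cL},\qquad H=\exp(\cL^{22}),\qquad R=2\lfloor\cL^{23}\rfloor. \]
Each $\ell\in\cB$ is written $\ell=ph$, with $p\in\cP_0$ and $h=p_1\cdots p_J\leq K$. Note that $\Delta^3K^2\leq P$ and $H^R=x^{o(1)}$.

\subsubsection{Applying the dispersion method}

Opening the square, we sum over the solutions to
\[ mn'=\ell'k+1,\qquad m'n=\ell k+1. \]
Since $c(n)\ll_\ee1$, the pairs with $(\ell,\ell')>1$ contribute $O(xL/\min_jP_j)$, which is acceptable. Let $\Sigma'$ be the contribution of the other pairs. For these, eliminating $k$ gives the equivalent equation $\ell mn'-\ell'm'n=\ell-\ell'$.

Let $\cD$ be the set of products of $s-1$ primes from each of $\cP_1,\dots,\cP_J$, with repetitions allowed. A \emph{label} is an integer $D=d\ell$ with $d\in\cD$ and $\ell\in\cB$. We write $D=pf$ with $p\in\cP_0$, and call $p$ the \emph{large prime} of $D$. Each $f$ has at most $\Delta$ factorisations $f=dh$. All labels are at most $H$, and their number is
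\begin{equation}\label{eq:labels}
|\cP_0|\,|\cD|\prod_{j=1}^J\frac{|\cP_j|+s-1}{s}\ll\frac{L|\cD|}\Delta.
\end{equation}
Two labels are \emph{adjacent} if they have the form $d\ell$ and $d\ell'$, with $d\in\cD$ and coprime $\ell,\ell'\in\cB$. In that case $d$ is their greatest common divisor.

Consider the triples $u=(m,n,D)$, where $D$ is a label and $n\in(N,2N]$ is $x^\ee$-rough. We join $u$ and $u'$ by an edge if their labels are adjacent and
\begin{equation}\label{eq:edge}
Dmn'-D'm'n=D-D'.
\end{equation}
A common prime factor of $Dm$ and $n$ would divide $D-D'$, which is impossible as $0<|D-D'|<x^\ee$. So we keep only the triples with $(Dm,n)=1$. Define the Hermitian weight
\[ W(u,u')=\one_{2\leq mn'\leq x}\,\one_{2\leq m'n\leq x}\,\e\big(\alpha(mn'-m'n)\big) \]
on edges, and $W=0$ elsewhere. With $\psi(u)=\beta_m\overline{\gamma_n}$, we have
\begin{equation}\label{eq:lift}
|\cD|\,\Sigma'=\sum_{u,u'}\psi(u)\overline{\psi(u')}W(u,u'),\qquad\sum_u|\psi(u)|^2\ll\frac{xL|\cD|}\Delta.
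\end{equation}

\subsubsection{A Diophantine condition}

For a label $D=pf$, let $\cY(D)$ consist of the integers $qd$ with $1\leq q\leq K$, and the non-zero differences $dh'-d'h''$. Here $d,d'$ run over the elements of $\cD$ dividing $f$, and $h',h''$ over the products $p_1\cdots p_J$. Thus $|\cY(D)|\leq2\Delta^2K^2$. Put $\rho=\overline{Dm}/n$, where the bar denotes the inverse modulo $n$. We call $u$ \emph{good} if
\begin{equation}\label{eq:good}
\|\rho y\|>2/P\qquad\text{for all }y\in\cY(D).
\end{equation}

Each $y$ is coprime to $n$. So, given $D$ and $n$, condition~\eqref{eq:good} fails for $O(|\cY(D)|N/P)$ classes $m$ modulo $n$. Given such a class, and one of the $O(\Delta L)$ adjacent labels $D'=d\ell'$, equation~\eqref{eq:edge} determines $n'$ modulo $n$, hence $n'$ itself. It also forces $mn'\equiv1\pmod{\ell'}$, which leaves $O(x/(N^2L))$ values of $m\leq x/N$. For each $D$, the triples which are not good therefore account for $O(x\Delta^3K^2/P)=O(x)$ edges in~\eqref{eq:lift}. By~\eqref{eq:labels} their contribution is acceptable, and we delete them.

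\subsubsection{Windows}

Place the triple $u$ at the point $Dm/n$ of the real line, and let $Z=\lfloor N^2/H\rfloor$. By~\eqref{eq:edge}, each edge has length at most $1/Z$. For integers $0\leq j<Z$ and $0\leq t<T:=\lfloor Hx/N^2\rfloor+1$, consider the window
\[ t+[j/Z,(j+2)/Z). \]
We assign to it the edges whose left end lies in its first half. Let $W_{j,t}$ be the resulting Hermitian matrix. Every edge contributing to~\eqref{eq:lift} is assigned exactly once, every triple lies in at most two windows, and $ZT\ll x$.

Fix $j$ and write $Dm=a+tn$. A \emph{vertex} is a triple $(a,n,D)$, with $n$ and $D$ as before, such that $a/n\in[j/Z,(j+2)/Z)$ is reduced and~\eqref{eq:good} holds for $\rho=\bar a/n$. It is \emph{present at $t$} if $D\mid a+tn$. The matrix $W_{j,t}$ is indexed by the vertices present at $t$. Equation~\eqref{eq:edge} becomes
\begin{equation}\label{eq:edge2}
an'-a'n=D-D',
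\end{equation}
which does not involve $t$. A neighbour of a given vertex is determined by its label.

If there are any vertices, pick one of their fractions $a^+/n^+$. Choose $a^-,n^-$ with $a^+n^--a^-n^+=1$ and $1\leq n^-\leq n^+$. Each vertex satisfies
\[ (a,n)=x_1(a^+,n^+)+x_2(a^-,n^-) \]
with integers $x_1,x_2\ll H$, and $x_2$ determines $x_1$. So there are $O(H^2)$ vertices. To each we attach the linear form $\lambda$ with coefficients $(x_1,x_2)$, so that $n=\lambda(n^+,n^-)$. By~\eqref{eq:edge2}, neighbours satisfy $\det(\lambda,\lambda')=D-D'$. Each pair $(n^+,n^-)\in[1,2N]^2$ arises from $O(1)$ values of $j$.

\subsubsection{Counting neighbours}

Fix a vertex $(a,n,D)$, with $D=pf$. We prove two bounds for its neighbours $(a',n',D')$, with $D'=p'f'$.
\begin{enumerate}
\item[(a)] For any $t$ with $f\mid a+tn$, the sum of $1/p'$ over the neighbours with $f'\mid a'+tn'$ is $O(\Delta)$.
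\item[(b)] For any $t$ and any $p'\in\cP_0$, at most one neighbour with large prime $p'$ satisfies $p'\mid a'+tn'$.
\end{enumerate}
By~\eqref{eq:edge2} there is an integer $b$ with $n'=\bar a(D-D')-bn$, so that
\begin{equation}\label{eq:b}
b=\rho(D-D')-n'/n,\qquad n(a'+tn')=(a+tn)n'-D+D'.
\end{equation}

For (a), fix $d$ and $h'$, with $f=dh$ and $f'=dh'$, and write $a+tn=f\mu$. The second identity in~\eqref{eq:b} gives $\mu n'\equiv p\pmod{h'}$. So $n'$, and hence $b$, lies in a class modulo $h'$ which does not depend on $p'$. The first identity then gives $\|\rho dp'-\xi\|\leq2/h'$ for some $\xi$ independent of $p'$. By Dirichlet's theorem, $\rho d$ is within $1/(qP)$ of a reduced fraction of denominator $q\leq P$. By~\eqref{eq:good}, $q>K\geq h'$. The number of possible $p'$ is therefore
\[ \ll(P/q+1)(q/h'+1)\ll P/h'. \]
Summing over $d$ and $h'$, and using $\sum1/h'\leq1$, proves (a).

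For (b), the same identities show that $n'$, and hence $b$, is determined modulo $p'$, because $p'\nmid D$. Two neighbours with labels $p'f'$ and $p'f''$ thus satisfy $\|\rho(f'-f'')\|\leq2/P$. By~\eqref{eq:good}, $f'=f''$.

\subsubsection{The trace}

We shall prove that
\begin{equation}\label{eq:trace}
\sum_{j,t}\operatorname{tr}(W_{j,t}^R)\ll xH^2\Delta\big(\tfrac12\Delta^{3/4}\big)^R.
\end{equation}
The left side is a sum over $j$, over closed walks $(a_i,n_i,D_i)$ with $i\in\Z/R\Z$, and over those $t$ at which all vertices of the walk are present. These $t$ form at most one class modulo $M:=\operatorname{lcm}(D_i)\leq H^R\leq T$. Let $p_i$ now denote the large prime of $D_i$. Call the walk \emph{oscillating} if for some $i$,
\begin{equation}\label{eq:osc}
p_i\neq p_{i'}\ \text{ for all }i'\neq i,\qquad\text{and}\qquad D_{i+1}\not\equiv D_{i-1}\pmod{p_i}.
\end{equation}

\emph{Oscillating walks.} The phase of a walk is $\alpha\sum_im_i(n_{i+1}-n_{i-1})$, where $m_i=(a_i+tn_i)/D_i$. When $t$ increases by $M$, it increases by $\alpha\Gamma(n^+,n^-)$, where
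\[ \Gamma:=\sum_i\frac M{D_i}\lambda_i(\lambda_{i+1}-\lambda_{i-1}). \]
This is an integral binary quadratic form, with coefficients at most $\exp(\cL^{46})$. Take $i$ as in~\eqref{eq:osc}. Modulo $p_i$ only the $i$-th term remains. It is non-zero, because $p_i\nmid M/D_i$ and
\[ \det(\lambda_i,\lambda_{i+1}-\lambda_{i-1})=D_{i-1}-D_{i+1}\not\equiv0\pmod{p_i}. \]
Thus $\Gamma\neq0$. The size conditions in $W$ confine $t$ to an interval containing $O(x/N^2)$ members of its class. So the sum over $t$ is $\ll\min(x/N^2,\|\alpha\Gamma(n^+,n^-)\|^{-1})$.

Let $\eta=\exp(-\cL^{50})$. Suppose that $\|\alpha\Gamma(n^+,n^-)\|\leq N^2/(\eta x)$ for at least $\eta N^2$ pairs. Choose $\mathbf v$ among $(1,0)$, $(0,1)$ and $(1,1)$ with $\Gamma(\mathbf v)\neq0$. Some line of direction $\mathbf v$ contains $\gg\eta N$ of these pairs. Lemma~\ref{lem:rec} gives $\|k\Gamma(\mathbf v)\alpha\|\ll\eta^{-O(1)}/x$ with $1\leq k\ll\eta^{-O(1)}$. This is impossible, since $\alpha$ is minor. Hence
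\[ \sum_{n^+,n^-\leq2N}\min\big(x/N^2,\|\alpha\Gamma(n^+,n^-)\|^{-1}\big)\ll\eta x. \]
For given $j$, a walk is determined by the sequence $(\lambda_i,D_i)$, and there are at most $\exp(\cL^{46})$ such sequences. The oscillating walks therefore contribute $O(x)$.

\emph{Other walks.} We bound the weights by $1$. The number of admissible $t$ is at most $2T$ times the probability that all vertices are present, for a random $t\in\prod_p\Z_p$. We condition on the components of $t$ at the primes outside $\cP_0$. The conditional probability is then either $0$ or $\prod1/p$, the product being over the distinct large primes of the walk.

There are $O(H^2)$ choices for the vertex of index $0$. We sum over the steps $i=1,\dots,R$ in turn, and distinguish three kinds of step.
\begin{itemize}
\item The prime $p_i$ has already occurred. Then $t$ is known modulo $p_i$, and by (b) there are at most $R$ possible steps, each of weight $1$.
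\item The prime $p_i$ is new, $i\geq2$, and $D_i\equiv D_{i-2}\pmod{p_{i-1}}$. Each value of $D_i/p_i$ allows at most one $p_i$. The total weight is at most $\Delta K/P\leq1$.
\item Any other step. Its prime is new, and by (a) the total weight is at most $C\Delta$, for a constant $C\geq1$.
\end{itemize}
Suppose that a walk which is not oscillating has $k$ steps of the first two kinds. Among the indices $1\leq i<R$, at most $2k$ violate the first condition in~\eqref{eq:osc}. At most $k$ violate the second, since step $i+1$ is then of the first two kinds. So $3k\geq R-1$. These walks contribute
\[ \ll ZTH^2(3C\Delta)^R(R/\Delta)^{(R-1)/3}. \]
Since $3C\Delta^{2/3}R^{1/3}\leq\frac12\Delta^{3/4}$, this proves~\eqref{eq:trace}.

\subsubsection{End of the proof of Lemma~\ref{lem:typeII}}

The exponent $R$ is even. By~\eqref{eq:trace}, the operator norm of $W_{j,t}$ exceeds $\Delta^{3/4}$ for only $O(xH^2\Delta2^{-R})$ windows. Each window has $O(H^4)$ edges, so together these contribute $O(x)$ to~\eqref{eq:lift}. The other windows contribute at most
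\[ 2\Delta^{3/4}\sum_u|\psi(u)|^2\ll xL|\cD|\Delta^{-1/4}. \]
Dividing by $|\cD|$ gives~\eqref{eq:goal}. \qed

\subsection{Proof of Proposition~\ref{prop:minor}}

Let $B(n)=\tilde r(n-1)\e(\alpha n)$. By~\eqref{eq:upper}, we have $\sum_{p\leq t}r(p-1)\ll t/\log t$. In view of this and of~\eqref{eq:rtilde}, it suffices to prove that
\[ \sum_{1<n\leq x}\frac{\Lambda(n)}{\log n}B(n)=o(x/\log x). \]
Fix $0<\ee<1/20$. With a negligible error we restrict to $x^\ee$-rough $n$. For these, Linnik's identity reads
\[ \frac{\Lambda(n)}{\log n}=\sum_{j\leq1/\ee}\frac{(-1)^{j-1}}j\sum_{n=n_1\cdots n_j,\ n_i>1}1. \]

Consider $j=1$. Let $\theta^-\leq\theta^+$ be the minorant and majorant of the rough integers given by the fundamental lemma with level $x^{1/10}$. By Lemma~\ref{lem:circle}, replacing the roughness condition by $\theta^+$ costs
\[ \ll\sum_{1<n\leq x}(\theta^+-\theta^-)(n)r(n-1)\ll\ee^{-1}\e^{-1/(10\ee)}\frac x{\log x}. \]
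The sum with $\theta^+$ is negligible by Lemma~\ref{lem:typeI} and~\eqref{eq:saving}.

For $j\geq2$, we sort the terms by the first index $i$ such that $n_i\leq x^{1/2-\ee^3}$, and split $n_i$ dyadically. This gives $O_\ee(\log x)$ convolutions with coefficients $O_\ee(1)$. They are negligible by Lemma~\ref{lem:typeII}, applied with $\ee^3$ in place of $\ee$. If there is no such index, then $j=2$ and the smaller factor lies in $(x^{1/2-\ee^3},x^{1/2}]$. By Lemma~\ref{lem:circle} and an upper bound sieve, these terms contribute
\[ \ll\sum_{\substack{x^{1/2-\ee^3}<n_1\leq x^{1/2}\\ n_1\ x^\ee\text{-rough}}}\frac x{\ee\,n_1\log x}\ll\frac{\ee x}{\log x}. \]
Letting $\ee\to0$ finishes the proof. \qed

\section{The major arcs}\label{sec:major}

We now prove Proposition~\ref{prop:expsum}, keeping the parameter $Q$. The period $W=\prod_{p\leq v}p$ of $\Lambda_v$ is at most $(\log\log x)^2$.

Suppose first that $\alpha$ is minor. We write the sum involving $\Lambda_v$ as a sum over $a^2+b^2<x$, expand $\Lambda_v$ in additive characters of $(a,b)$, and apply Weyl's inequality in $a$. This gives $O(W^3xQ^{-1/2}\log x)=o(x)$. Together with Proposition~\ref{prop:minor}, it settles this case.

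\subsection{Truncating the divisor sum}

Suppose now that $\alpha$ is not minor, and fix $j\geq1$. By~\eqref{eq:upper}, the integers with $2^j\mid n-1$ contribute $O(2^{-j}x)$. For the others, let $m$ be the odd part of $n-1$. If $m\equiv3\pmod4$, then $r(n-1)=0$. If $m\equiv1\pmod4$ and $m$ is not a square, then
\[ r(n-1)=8\sum_{d\mid n-1,\ d<\sqrt m}\chi(d). \]
Squares $m$, and integers $n\leq x/(\log x)^{10}$, contribute negligibly. By Lemma~\ref{lem:hooley}, we may replace the condition $d<\sqrt m$ by $d\leq Y$. The remaining conditions on $n$ have period $2^{j+1}$, and we expand them in additive characters. It now suffices to prove that
\begin{equation}\label{eq:major}
\sum_{d\leq Y}\chi(d)\sum_{\substack{n\leq x\\ n\equiv1\ ({\rm mod}\ d)}}(\Lambda-\Lambda_v)(n)\e(\alpha n)\ll xv^{-1/2}
\end{equation}
for $\alpha=a/q+\lambda$, where $(a,q)=1$, $q\leq Q^2$ and $|\lambda|\leq Q/x$.

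\subsection{The main terms}

We use the Bombieri--Vinogradov theorem with the exceptional character kept apart; see~\cite[Chapters~20 and~28]{Davenport}. For some $c>0$ and all $K\leq\sqrt x$,
\begin{multline*}
\sum_{k\leq K}\max_{\substack{(b,k)=1\\ 1\leq t\leq x}}\Big|\sum_{\substack{n\leq t\\ n\equiv b\ ({\rm mod}\ k)}}\Lambda(n)-\frac1{\varphi(k)}\int_1^t\big(1-\one_{q_1\mid k}\,\chi_1(b)y^{\beta-1}\big)\dd y\Big|\\
\ll\big(K\sqrt x+x\e^{-c\sqrt{\log x}}\big)(\log x)^6.
\end{multline*}
Here $\chi_1$ is the possible real primitive character, of conductor $q_1\leq\exp(\sqrt{\log x})$, with a real zero $\beta=1-O((\log x)^{-1/2})$. Its term is omitted if it does not exist. The classical bound $1-\beta\gg q_1^{-1/2}(\log q_1)^{-2}$ gives $q_1>4W$. So $q_1$ has a prime factor larger than $v$.

Let $\mu_p(n)=\frac p{p-1}\one_{p\nmid n}$. For $\psi\in\{1,\chi_1\}$, factor $\psi(n)\e(an/q)=\prod_p\xi_p(n)$ by the Chinese remainder theorem, and set
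\[ h_p(k):=p^k\int_{\Z_p}\mu_p(n)\xi_p(n)\one_{p^k\mid n-1}\,\dd n,\qquad h_\psi(d):=\prod_ph_p(v_p(d)). \]
We apply the theorem to the moduli $[d,q]$ and sum by parts. The contribution of $\Lambda$ to~\eqref{eq:major} is
\[ \int_1^x\e(\lambda y)\sum_{d\leq Y}\frac{\chi(d)}d\big(h_1(d)-y^{\beta-1}h_{\chi_1}(d)\big)\dd y+O(x/\log x), \]
because $\log Q=(\log x)^{1/100}$ and $Y=\sqrt x\exp(-(\log x)^{1/40})$. By periodicity, the contribution of $\Lambda_v$ has the same form, without the term in $\chi_1$, and with $\mu_p$ replaced by $1$ for $p>v$.

In all cases $|h_p(k)|\leq2$. If $\xi_p=1$, then $h_p(0)=1$ and $h_p(1)=h_p(2)=\dots=1+O(1/p)$. So $h_\psi=1*h'$ with $\sum_k|h'(k)|k^{-1/2}\ll x^{o(1)}$. It follows that
\[ \sum_{d\leq Y}\frac{\chi(d)h_\psi(d)}d=\frac\pi4\prod_p\gamma_p+O(x^{-1/5}),\qquad\gamma_p:=\int_{\Z_p}\mu_p(n)r_p(n-1)\xi_p(n)\,\dd n, \]
where $r_p(m)=(1-\chi(p)/p)\sum_{k\leq v_p(m)}\chi(p^k)\geq0$.

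The integral of $\mu_p(n)r_p(n-1)$ is $\kappa_p$, and it is $1$ when $\mu_p$ is replaced by $1$. Hence $|\gamma_p|\leq1+O(p^{-2})$ always. In both versions, $\int|\mu_p(n)r_p(n-1)-1|\,\dd n\ll1/p$. When $\xi_p\neq1$, the bound for Gauss sums therefore gives $\gamma_p\ll p^{-1/2}$.

It follows that the term in $\chi_1$ is $O(xv^{-1/2})$. The same holds for the two other main terms if $q$ has a prime factor larger than $v$. If it has none, their Euler products agree at all $p\leq v$, and differ by the factor $\prod_{p>v}\kappa_p=1+O(1/v)$. This proves~\eqref{eq:major}, and with it Proposition~\ref{prop:expsum}. \qed

\section{Application to primes of the form $a^2+b^2+1$}\label{sec:appl}

\subsection{Proof of Theorem~\ref{thm:main}}

Take $v=\log\log\log X$ and $G(n)=\Lambda(n+1)-\Lambda_v(n+1)$. The hypothesis~\eqref{eq:hyp} is trivial for $x\leq X$, and follows from Proposition~\ref{prop:expsum} for larger $x$. Theorem~\ref{thm:inverse} gives the result with $v$ in place of $w$. To pass from $v$ to $w$, apply Lemma~\ref{lem:sieve}(ii) with $\sigma=1$ and $u$ arbitrarily large. The error is $O(X^2\min(v,w)^{-1/16})+o(X^2)$. \qed

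\subsection{Proof of Corollaries~\ref{cor:density} and~\ref{cor:equi}}

Proper prime powers contribute $O(X^{3/2})$ to~\eqref{eq:question}. In Corollary~\ref{cor:equi}, for fixed $w$, the main term of Theorem~\ref{thm:main} is asymptotic to $\delta_A\delta_BX^2\prod_{p\leq w}\kappa_p$. We let $w\to\infty$. The result follows, since $\log(a^2+b^2+1)\sim2\log X$ outside a negligible set of pairs.

For Corollary~\ref{cor:density}, fix $w\geq5$. For each prime $p\neq3$, we construct a probability measure on $(\Z/p\Z)^2$ with uniform marginals which avoids the conic $a^2+b^2+1=0$. For $p=2$, take the uniform measure on the diagonal.

Let $p\geq5$. The conic is symmetric in $a$ and $b$. It has two points in each row, except that it has one when $a^2=-1$, and none when $a$ lies in a certain set $U$ of size $(p-1)/2\geq2$. Choose a cyclic permutation $a\mapsto a^+$ of $U$. Add to the conic the points $(a,a)$ with $a^2=-1$, and the points $(a,a)$ and $(a,a^+)$ with $a\in U$. The new set has exactly two points in each row and each column. We take the uniform measure on its complement, which has density $p/(p-2)$.

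Let $\mu$ be the product of these measures over $p\leq w$, $p\neq3$. Its density is
\[ \ll(\log w)\prod_{p\leq w,\ p\neq3}\frac p{p-1}\one_{p\nmid a^2+b^2+1}. \]
Let $\alpha_j$ and $\beta_j$ be the relative densities of $A$ and $B$ in the class $j$ modulo $3$. Modulo $3$, we keep only the pairs $(a,b)\equiv(0,1)$ and $(1,0)$. We apply the inequality $yy'\geq y+y'-1$, valid on $[0,1]^2$, to the relative densities of $A$ and $B$ in the classes modulo $\prod_{p\leq w}p$, and integrate against $\mu$. This gives
\[ \sum_{a\in A,\ b\in B}\Lambda_w(a^2+b^2+1)\gg\frac{X^2}{\log w}\big(\alpha_0+\beta_1+\alpha_1+\beta_0-2+o(1)\big). \]
Since $\alpha_2+\beta_2\leq2$, the bracket is at least $3\ee+o(1)$. For $w$ large in terms of $\ee$, this lower bound dominates the error term of Theorem~\ref{thm:main}. \qed

\subsection{Proof of Theorem~\ref{thm:HL}}

Take $w=\frac12\log X$, and let $\mathfrak S(b)$ be the product in the statement. The period of $\Lambda_w$ is $X^{1/2+o(1)}$, so
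\[ \sum_{a\leq X}\Lambda_w(a^2+b^2+1)=\mathfrak S(b)X+O(X^{2/3}). \]
Theorem~\ref{thm:main}, with $f=1$ and $g$ a suitable choice of signs, gives
\[ \sum_{b\leq X}\Big|\sum_{a\leq X}\Lambda(a^2+b^2+1)-\mathfrak S(b)X\Big|=o(X^2). \]
The symbol $\big(\frac{-b^2-1}p\big)$ has mean $O(1/p)$ as $b$ runs modulo $p$. By periodicity, $\sum_{b\leq X}\mathfrak S(b)^{-1}\ll X$. Hence $\mathfrak S(b)\geq\ee$ for all but $O(\ee X)$ integers $b\leq X$, and the theorem follows. \qed

\end{document}
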